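\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,cite}
\usepackage[left=2.6cm,right=2.6cm,top=2.9cm,bottom=2.9cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ss}{\mathbf{S}}
\newcommand{\Hh}{\mathbf{H}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pp}{\mathsf{p}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
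\DeclareMathOperator{\arsinh}{arsinh}

\title[Degenerate singular Yamabe metrics]{Degenerate singular Yamabe metrics
on a sphere with four punctures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C18, 53C21, 35J61, 35B33, 58D27}
\keywords{singular Yamabe problem, Delaunay metrics, moduli space,
nondegeneracy, large dimension}

\begin{document}

\begin{abstract}
The complete conformal metrics of constant positive scalar curvature on a
twice-punctured sphere form a connected family, and all of them are
nondegenerate. We prove that in high dimensions both properties fail for four
punctures, and for every larger even number. The moduli space can have
arbitrarily many compact components. It can also have a compact component in
which every metric carries a square-integrable Jacobi field, which answers a
question going back to Mazzeo, Pollack and Uhlenbeck. The proof uses the
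dimension as a large parameter and reduces the equation to a problem about
nearest neighbors in hyperbolic space.
\end{abstract}

\maketitle

%====================================================
\section{Introduction}
%====================================================
The singular Yamabe problem asks for complete conformal metrics of constant
scalar curvature on the complement of a closed set. For positive curvature and
finitely many punctures in the round sphere, existence has been known since the
work of Schoen \cite{Schoen88}, and the next task is to describe all the
solutions. Two basic questions are whether the space of solutions is connected
and whether the linearized equation is always free of decaying solutions. We
answer both in the negative.

Let $n\geqslant3$, let $g_\circ$ be the round metric and let
$\Lambda\subset\Ss^n$ be a set of $k\geqslant2$ points. We write
\[
a=\frac{n-2}{2}\quad{\rm and}\quad p=\frac{n+2}{n-2}=1+\frac2a .
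\]
The metric $g=U^{2/a}g_\circ$ has scalar curvature $n(n-1)$ precisely when
\begin{equation}\label{eq:sph}\tag{$\mathcal Y^\circ_{n,\Lambda}$}
-\Delta_{g_\circ}U+a(a+1)U=a(a+1)U^p\quad{\rm on}\quad\Ss^n\setminus\Lambda .
\end{equation}
The marked moduli space $\cM^n_\Lambda$ is the set of complete metrics of this
kind, with the topology of smooth convergence on compact sets. A metric
$g\in\cM^n_\Lambda$ is \emph{degenerate} if the linearized equation
\[
\Delta_g\psi+n\psi=0
\]
has a nonzero solution in $L^2(\Ss^n\setminus\Lambda,g)$, and
\emph{nondegenerate} otherwise.

The case $k=2$ is well understood. By Caffarelli, Gidas and Spruck \cite{CGS},
the moduli space is an open disc of Delaunay metrics, and each of them is
nondegenerate \cite{MPU}. Andrade, DelaTorre, do \'O, Ratzkin and Wei
\cite{ADORW} extended the classification and the nondegeneracy to the fractional
curvature of order $s<1$ close to one. The classification was then obtained for
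all $s\in(0,1)$ by Jin, Liao and Xiong \cite{JLX}, for all integer orders by
K\"onig \cite{Konig}, and for all $s\in(0,\frac n2)$ in \cite{ADKRWY}. The
moduli spaces with more punctures are one of the intended applications of these
results; see \cite[\S~6]{ADORW}.

For $k\geqslant3$ the global picture has remained open even for scalar
curvature. Solutions with small necks were constructed in \cite{Schoen88,MP};
see \cite{ChenMa,LiZhang} for recent existence results on other manifolds and for
other singular sets. Pollack \cite{Pollack} proved compactness when the necksizes
stay away from zero. Mazzeo, Pollack and Uhlenbeck \cite{MPU} showed that
$\cM^n_\Lambda$ is locally a real analytic set, and that it is a manifold of
dimension $k$ near each nondegenerate metric. Their work left open whether
degenerate metrics exist. To our knowledge no example has been found since, and
no $\cM^n_\Lambda$ was known to be disconnected. The closest analogy pointed the
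other way: the coplanar, Alexandrov-embedded constant mean curvature surfaces of
genus zero with $k$ ends form a connected space \cite{GKS}, and all of them are
nondegenerate \cite{GKKRS}.

In order to compare different dimensions, we place the punctures on an equatorial
sphere $\Ss^2\subset\Ss^n$. Our first theorem concerns connectedness.

\begin{theorem}\label{thm:components}
Let $k\geqslant4$ be even and let $N\in\N$. There exist $n_0\in\N$ and a nonempty
open set of $k$-point configurations $\Lambda\subset\Ss^2$ for which
$\cM^n_\Lambda$ has at least $N$ compact connected components whenever
$n\geqslant n_0$. Moreover, there is a configuration $\Lambda$ for which the
number of compact components tends to infinity with $n$.
\end{theorem}

Any four points lie on a round two-sphere, so for $k=4$ the conclusion holds on an
open set of quadruples in $\Ss^n$. The necksizes are bounded below on a compact
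component. Hence these metrics cannot be deformed, with the punctures fixed, to
metrics with arbitrarily small necks.

Our second theorem concerns the linearized equation.

\begin{theorem}\label{thm:degenerate}
Let $k\geqslant4$ be even. There exists $n_0\in\N$ such that for every
$n\geqslant n_0$ there is a set $\Lambda$ of $k$ points on a round circle for
which $\cM^n_\Lambda$ has a compact connected component consisting entirely of
degenerate metrics. These metrics are obstructed: there are configurations
$\Lambda_\nu\to\Lambda$ such that no element of the component is a limit of
metrics $g_\nu\in\cM^n_{\Lambda_\nu}$.
\end{theorem}

The proof has an analytic part and a geometric part. When $\Lambda\subset\Ss^2$,
equation \eqref{eq:sph} reduces to an equation on $\Hh^3$ in which $n$ is only a
parameter, as we recall in \S~\ref{sec:prelim}. The round metric becomes a bump of
width $n^{-1/2}$. Thus bumps at a \emph{fixed} distance interact weakly as
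$n\to\infty$, whereas in a fixed dimension they must be far apart. In
\S~\ref{sec:estimates} we prove estimates that are uniform in $n$ and show that
each bump feels only its nearest neighbors.

In \S~\ref{sec:traps} we arrange bumps periodically along two nearly parallel
geodesics. This gives two Delaunay metrics, with four parameters in all. An extra
bump can rest between the two chains if these parameters satisfy a certain
inequality. We place five extra bumps so that the five inequalities cut out a
small simplex, which disappears as the geodesics move together. In
\S~\ref{sec:components} we show that the simplex confines a nonempty compact open
set of solutions. In \S~\ref{sec:degenerate} we observe that the last solutions
to survive must be degenerate. Some open problems are listed in
\S~\ref{sec:outlook}.

Several ingredients have precedents. Balanced configurations of spheres go back to
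\cite{Schoen88} and to Kapouleas \cite{Kapouleas}, and chains and networks of
spikes appear in \cite{Malchiodi,AMPW}. The role of distance functions in
locating spikes is familiar from \cite{GuiWei,GrossiPistoia}. The limit $p\to1$
and its Gaussian ground state are studied in \cite{WangZhang,DMS}. What is new
here is the use of the dimension to make such configurations available in the
conformally flat problem, together with the confinement argument.

\begin{remark}
Our argument gives no explicit value of $n_0$. The Yamabe equation is known to
behave differently in high dimensions \cite{Brendle,HJWXZ}, but those examples
depend on a background that is not conformally flat. Here the background is the
round sphere.
\end{remark}

%====================================================
\section{Qualitative properties of singular Yamabe metrics}\label{sec:prelim}
%====================================================
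This section collects standard facts that hold in a fixed dimension
$n\geqslant4$. We first pass to hyperbolic space, and then discuss the ends.

\subsection{Rotational symmetry}
Write points of $\Ss^n$ as $(x',x'')\in\R^3\times\R^{n-2}$, so that
$\Ss^2=\{x''=0\}$.

\begin{lemma}\label{lem:symmetry}
If $\Lambda\subset\Ss^2$ and $U^{2/a}g_\circ\in\cM^n_\Lambda$, then $U$ depends
only on $x'$.
\end{lemma}

\begin{proof}
By Schoen's convexity theorem \cite{Schoen91} (see also \cite{Pollack}), every
round ball with closure in $\Ss^n\setminus\Lambda$ has convex boundary with
respect to $g$. Both hemispheres bounded by an equator containing $\Ss^2$ are
exhausted by such balls. The equator therefore has zero mean curvature, and the
normal derivative of $U$ vanishes on it. Hence $U$ is constant on each sphere
$\{x'={\rm const}\}$.
\end{proof}

The metric $|x''|^{-2}g_\circ$ identifies $\Ss^n\setminus\Ss^2$ with
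$\Hh^3\times\Ss^{n-3}$, and $\Ss^2$ with the ideal boundary of $\Hh^3$. In this
\emph{hyperbolic gauge} the conformal factor is $u=|x''|^aU$, and it solves
\begin{equation}\label{eq:hyp}\tag{$\mathcal Y_a$}
\mathcal E(u):=-\Delta u+a(a-2)u-a(a+1)u^p=0\quad{\rm in}\quad\Hh^3 .
\end{equation}
For each $x_0\in\Hh^3$ the function $\sech^a d(\cdot,x_0)$ is a solution, and it
represents a smooth round metric on $\Ss^n$.

We use Fermi coordinates $(t,z)\in\R\times\R^2$ around a geodesic $\gamma$, so
that $|z|=\dist(\cdot,\gamma)$. They satisfy
\begin{equation}\label{eq:fermi}
\begin{aligned}
\cosh d\big((t,z),(t',0)\big)&=\cosh|z|\cosh(t-t'),\\
\cosh d\big((t,z),(t',z')\big)&\geqslant\cosh|z|\,\big(\cosh(t-t')-1\big).
\end{aligned}
\end{equation}

\subsection{Delaunay ends}
If $\gamma$ joins two punctures, then $v=u\cosh^a|z|$ is the conformal factor of
$g$ on the cylinder $\R\times\Ss^{n-1}$, with axial variable $t$. Away from the
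other punctures it solves $-\Delta v+a^2v=a(a+1)v^p$. A \emph{Delaunay solution}
is a positive periodic solution that depends only on $t$. By \cite{CGS,KMPS}, $v$
is asymptotic to a Delaunay solution as $t\to\infty$. The Pohozaev integral
\[
\mathcal H(v)=\int_{\{t\}\times\Ss^{n-1}}
\big(v_t^2-|\nabla_{\Ss^{n-1}}v|^2-a^2v^2+a^2v^{p+1}\big)
\]
is constant along an end. By \cite{CGS}, a nonnegative solution on the whole
cylinder is zero, spherical or Delaunay. In the first two cases $\mathcal H=0$.
In the third, $\mathcal H$ is negative and determines the solution up to
translation.

\begin{lemma}\label{lem:ends}
Let $\Lambda_\nu\to\Lambda$, and let $g_\nu\in\cM^n_{\Lambda_\nu}$ converge to
$g\in\cM^n_\Lambda$. Let $v_\nu$ and $v$ be the cylindrical conformal factors for
corresponding pairs of punctures, and let $v_\infty$ be the Delaunay asymptote of
$v$ at $t=\infty$. If $t_\nu\to\infty$, then a subsequence of $v_\nu(t_\nu+\cdot)$
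converges smoothly on compact sets to a translate of $v_\infty$.
\end{lemma}

\begin{proof}
The bound $U\leqslant C(n)\dist(\cdot,\Lambda)^{-a}$ of
\cite[Theorem~4.3]{Pollack} gives a subsequential limit on the whole cylinder.
Evaluating the Pohozaev integrals on a fixed cross section, we see that the limit
has invariant $\lim\mathcal H(v_\nu)=\mathcal H(v)=\mathcal H(v_\infty)$.
\end{proof}

The next lemma is the only place where nondegeneracy enters.

\begin{lemma}\label{lem:deform}
Let $g\in\cM^n_\Lambda$ be nondegenerate, with nonconstant Delaunay asymptotes.
For every $\Lambda'$ close to $\Lambda$ there is $g'\in\cM^n_{\Lambda'}$ such that
$g'\to g$ as $\Lambda'\to\Lambda$.
\end{lemma}

\begin{proof}
We use the deformation theory of \cite[\S\S~4--5]{MPU}. It provides complete
metrics $g_\lambda$, for small $\lambda\in\R^{2k}$, which arise from $g=g_0$ by
changing the two Delaunay parameters of each end. The change is made far out on
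the ends, by a conformal factor and a reparametrization. The map sending
$(\lambda,\psi)$ to the scalar curvature of $(1+\psi)^{2/a}g_\lambda$ minus
$n(n-1)$ is smooth between spaces of exponentially decaying functions. If $g$ is
nondegenerate, its differential at the origin is onto and has finite-dimensional
kernel.

Choose diffeomorphisms $\Phi_{\Lambda'}$ of $\Ss^n$, depending smoothly on
$\Lambda'$ and with $\Phi_\Lambda={\rm id}$, which map $\Lambda$ to $\Lambda'$ and
are rotations near each puncture. Replacing $g=U^{2/a}g_\circ$ by
$U^{2/a}\Phi_{\Lambda'}^*g_\circ$ changes the metric only on a fixed compact set.
We apply the implicit function theorem with $\Lambda'$ as a parameter, and push
the solution forward by $\Phi_{\Lambda'}$.
\end{proof}

%====================================================
\section{Estimates uniform in the dimension}\label{sec:estimates}
%====================================================
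We now let $a\to\infty$. After describing sums of spherical solutions, we estimate
the linearized operator, solve the equation up to Lagrange multipliers, and
compute the forces that determine those multipliers. In this section $a$ is
large. The constants $c,C$ and the error terms are uniform once the number $K$
below is fixed.

\subsection{Sums of spherical solutions}
For a finite or countable set $X=\{x_i\}\subset\Hh^3$ with at least two points,
put $w_i=\cosh d(\cdot,x_i)$, $d_{ij}=d(x_i,x_j)$ and $r=\dist(\cdot,X)$.

\begin{definition}
Let $K\geqslant10$. The set $X$ is \emph{$K$-regular} if $d_{ij}\geqslant1/K$ for
$i\ne j$ and $\sum_iw_i^{-1}\leqslant K\max_iw_i^{-1}$ on $\Hh^3$.
\end{definition}

By \eqref{eq:fermi}, a separated set that stays within a bounded distance of
finitely many geodesics is $K$-regular. Here $K$ depends only on the separation,
the distance and the number of geodesics. For a $K$-regular set we define
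\[
W_i=w_i^{-a},\quad W=\sum_iW_i,\quad\theta_i=\frac{W_i}{W},\quad q=W^{2/a},\quad
\bb_i=\nabla\log w_i,\quad\bb=\sum_i\theta_i\bb_i=-\frac1a\nabla\log W .
\]
Regularity gives
\begin{equation}\label{eq:basic}
\sech^ar\leqslant W\leqslant K\sech^ar,\qquad1-q=\tanh^2r+O(a^{-1}),\qquad
\sum_i\theta_i^{1/2}\leqslant K .
\end{equation}
We measure perturbations in the norm
\[
\|\phi\|_*=\sup_{\Hh^3}\frac{|\phi|}{\varrho}\quad{\rm with}\quad
\varrho=(a^{-1}+\tanh^2r)^2 .
\]
Let $\vartheta$ be the second largest of the weights $\theta_i$, let
$\Gamma=\{\vartheta\geqslant a^{-1/5}\}$ be the layer where two bumps compete, and
set
\[
S=\frac a2\Big(1-\sum_i\theta_i^p\Big)\quad{\rm and}\quad
\Theta=1-\sum_i\theta_i^2 .
\]
We have $0\leqslant S\leqslant\sum\theta_i\log(1/\theta_i)$ and
$1-\max\theta_i\leqslant K\vartheta^{1/2}$. Also, $\vartheta\leqslant e^{-ca}$
where $r\leqslant\frac1{4K}$, and $\varrho\geqslant c$ elsewhere. Together with
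\eqref{eq:basic}, this yields
\begin{equation}\label{eq:S}
S+\Theta\leqslant C\vartheta^{1/4}\leqslant
C\big(a^{-1/20}\varrho+\mathbf 1_\Gamma\big)\leqslant C\varrho
\quad{\rm and}\quad|\bb(x_i)|\leqslant Ce^{-ca}.
\end{equation}

Put $\kappa=1+1/a$ and
\[
\cA=-\frac1{2a}\Delta+\bb\cdot\nabla,\qquad\cL=\cA-\kappa q .
\]
Since each $W_i$ solves \eqref{eq:hyp}, every function $\psi$ satisfies
\begin{equation}\label{eq:conj}
\big(-\Delta+a(a-2)\big)(W\psi)=2aW\Big(\cA\psi+\kappa q\big(\tfrac a2-S\big)\psi\Big).
\end{equation}
For $u=W(1+\phi)$ it follows that
\begin{equation}\label{eq:phi}
\frac{\mathcal E(u)}{2aW}=\cL\phi-\kappa q\big((1+\phi)S+\mathcal N(\phi)\big)
\quad{\rm with}\quad\mathcal N(\phi)=\frac a2\big((1+\phi)^p-1-p\phi\big).
\end{equation}
Note that $\mathcal N(0)=\mathcal N'(0)=0$ and that
$\mathcal N''=p(1+\phi)^{p-2}$ is bounded for $|\phi|\leqslant\frac12$.

Finally, let $y_i=\sqrt a\exp_{x_i}^{-1}$ be rescaled normal coordinates at $x_i$.
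Fix a radial cutoff $\zeta\geqslant0$, $\zeta\not\equiv0$, supported in the unit
ball. For vectors $c_i\in T_{x_i}\Hh^3$ we set
\[
Y[c]=\sum_i\zeta(y_i)\langle c_i,y_i\rangle .
\]

\subsection{The linear estimate}
The error $S$ has size one on $\Gamma$. The next lemma shows that it nevertheless
produces a small response.

\begin{lemma}\label{lem:linear}
Let $X$ be $K$-regular and let $\phi\in\mathcal C^2(\Hh^3)$ be bounded. If
$\cL\phi=q\chi+Y[c]$ with $|\chi|\leqslant A_1\varrho+A_2\mathbf 1_\Gamma$, then
\begin{equation}\label{eq:linear}
\|\phi\|_*\leqslant C\Big(A_1+a^{-1/2}A_2+a^{3/2}\sup_i|\nabla\phi(x_i)|\Big).
\end{equation}
\end{lemma}

\begin{proof}
We build two barriers, use them outside the cores of the bumps, and treat the
cores by a blow-up argument.

\noindent{\it Step 1: The barriers.}

\noindent Taking $\psi=1$ in \eqref{eq:conj} gives $\Delta W/W=a^2(1-q)+O(a)$.
Since $\nabla q=-2q\bb$, we find
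\begin{equation}\label{eq:Aq}
\cA q=-q\big(1-q+|\bb|^2+O(a^{-1})\big).
\end{equation}
Hence $\Psi=(1-q)^2$ satisfies
\[
\cA\Psi=2q(1-q)\big(1-q+|\bb|^2+O(a^{-1})\big)-\frac4aq^2|\bb|^2 .
\]
Let $E=\{r\geqslant\rho_0/\sqrt a\}$, where $\rho_0>1$ is a large constant. By
\eqref{eq:basic} we have $1-q\geqslant\rho_0^2/(4a)$ on $E$, and therefore
\begin{equation}\label{eq:Psi}
\cL\Psi\geqslant\tfrac12q\Psi\quad{\rm and}\quad
c\varrho\leqslant\Psi\leqslant C\varrho\quad{\rm on}\quad E .
\end{equation}

Next, taking $\psi=\theta_i$ in \eqref{eq:conj} and using
$\theta_i^p\leqslant\theta_i$, we get $\cA\theta_i\leqslant\kappa qS\theta_i$.
Since $\nabla\theta_i=a\theta_i(\bb-\bb_i)$, this gives
\[
\cA\Theta\geqslant a\sum_i\theta_i^2|\bb_i-\bb|^2-2\kappa qS .
\]
At a point of $\Gamma$ there are $i\neq j$ with
$\theta_i,\theta_j\geqslant a^{-1/5}$. As $w_i^{-2}=q\theta_i^{2/a}$, both
$w_i^{-2}$ and $w_j^{-2}$ equal $q(1+o(1))$. By the law of cosines,
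\[
|\bb_i-\bb_j|^2=\frac{2\cosh d_{ij}}{w_iw_j}-\frac1{w_i^2}-\frac1{w_j^2}\geqslant cq .
\]
Using \eqref{eq:S}, we conclude that
\begin{equation}\label{eq:Theta}
\cL\Theta\geqslant q\big(ca^{3/5}\mathbf 1_\Gamma-C\varrho\big).
\end{equation}

\noindent{\it Step 2: Comparison on $E$.}

\noindent Let $B=A_1+a^{-1/2}A_2+\sup_{\Hh^3\setminus E}|\phi|/\varrho$ and
$\bar\phi=C_1B\Psi+a^{-1/2}A_2\Theta$. For a large constant $C_1$, the
inequalities \eqref{eq:Psi} and \eqref{eq:Theta} give
$\cL\bar\phi\geqslant|\cL\phi|$ on $E$ and $\bar\phi\geqslant|\phi|$ on
$\partial E$. The bounded function $\psi=(\pm\phi-\bar\phi)/\Psi$ then satisfies
\[
\cA'\psi+\frac{\cL\Psi}{\Psi}\psi\leqslant0\quad{\rm on}\quad E,\qquad
{\rm where}\quad\cA'=\cA-\frac1a\nabla\log\Psi\cdot\nabla .
\]
Fix an index $i$. On $E$ the functions $\cA'\log w_i$ and $\cA'\log q$ are
bounded, and by \eqref{eq:Aq} we have $\cA'\log q\leqslant-\frac12$ where
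$q\leqslant\frac14$. Thus, for large $C_2$, the function
$\Xi=\log w_i-C_2\log q$ is nonnegative and proper on $E$, and
$\cA'\Xi\geqslant-Cq$. At a positive maximum of $\psi-\varepsilon\Xi$ we obtain
$\frac12q\psi\leqslant C\varepsilon q$. Hence
$\psi\leqslant\varepsilon(\Xi+2C)$ on $E$ for every $\varepsilon>0$, and so
$\psi\leqslant0$. This proves $\|\phi\|_*\leqslant CB$.

\noindent{\it Step 3: The cores.}

\noindent Suppose that \eqref{eq:linear} fails along a sequence $a\to\infty$. We
normalize $\|\phi\|_*=1$, so that the bracket in \eqref{eq:linear} tends to zero.
By Step 2, there is an index $i$ for which $\psi=a^2\phi$, viewed as a function of
$y=y_i$, satisfies $\sup_{|y|\leqslant\rho_0}|\psi|\geqslant c$. Moreover
$|\psi|\leqslant(1+|y|^2)^2$, and $\cL$ converges to
$-\frac12\Delta+y\cdot\nabla-1$ on compact subsets of $\R^3$. Testing the equation
against $\zeta(y)y$ shows that $a^2c_i$ is bounded. A subsequence therefore
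converges in $\mathcal C^1_{\rm loc}$ to a nonzero function of polynomial growth
with
\[
-\tfrac12\Delta\psi+y\cdot\nabla\psi-\psi=\zeta(y)\langle c_\infty,y\rangle
\quad{\rm and}\quad\nabla\psi(0)=0 .
\]
Testing against $\langle c_\infty,y\rangle e^{-|y|^2}$ gives $c_\infty=0$. The
expansion in Hermite polynomials then shows that $\psi$ is linear. Hence $\psi=0$,
a contradiction.
\end{proof}

\subsection{The nonlinear problem}
In the following definition, $\delta=\delta(K)\in(0,\frac18)$ is a small constant
that is fixed in the proof of Proposition~\ref{prop:adapted}.

\begin{definition}
A smooth function $u=W(1+\phi)$ is \emph{adapted} to $X$, with \emph{multipliers}
$c_i$, if
\[
\|\phi\|_*\leqslant\delta,\qquad\nabla u=0\ \ {\rm on}\ X,\qquad
\mathcal E(u)=2aW\,Y[c].
\]
\end{definition}

\begin{proposition}\label{prop:adapted}
Let $X$ be $K$-regular and let $a$ be large.
\begin{itemize}
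\item[{\rm(i)}] If $u$ is adapted to $X$, then $\|\phi\|_*\leqslant Ca^{-1/20}$
and $|\nabla\phi|=o(a)$. In the coordinates $y_i$, the function $u$ converges to
$e^{-|y|^2/2}$ in $\mathcal C^2_{\rm loc}$, uniformly in $i$.
\item[{\rm(ii)}] If $u$ is adapted to $X$, then $X$ equals
$X(u):=\{\nabla u=0\}\cap\{u\geqslant\frac12\}$. At these points $u>\frac34$ and
the Hessian of $u$ is negative definite.
\item[{\rm(iii)}] If $X$ is finite, there is exactly one adapted function. This
function and its multipliers depend continuously on $X$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{eq:phi}, the equations for $\phi$ are
\begin{equation}\label{eq:fixed}
\cL\phi=\kappa q\big((1+\phi)S+\mathcal N(\phi)\big)+Y[c]\quad{\rm and}\quad
\nabla\phi(x_i)=a\big(1+\phi(x_i)\big)\bb(x_i).
\end{equation}
Lemma~\ref{lem:linear} and \eqref{eq:S} give
$\|\phi\|_*\leqslant C(a^{-1/20}+\|\phi\|_*^2)$, which is the first claim of (i)
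if $\delta$ is small. Testing as in Step 3 above shows that $c_i\to0$. Elliptic
estimates in the coordinates $y_i$ now give the convergence to the Gaussian. Since
$\Delta\phi-2a\bb\cdot\nabla\phi=O(a)$, estimates on balls of radius $1/a$ give
$|\nabla\phi|\leqslant C(a\sup|\phi|+1)$. Part (ii) follows from (i), because
$u\geqslant\frac12$ forces $r\leqslant C/\sqrt a$.

If $X$ is finite, then $W$ is the conformal factor of a smooth metric $g_W$ on
$\Ss^n$, and $q^{-1}\cL=-\frac1{2a}(\Delta_{g_W}+n)$. Consequently the map
\[
(\phi,c)\longmapsto\Big(q^{-1}\big(\cL\phi-Y[c]\big),\ \big(\nabla\phi(x_i)\big)_i\Big)
\]
is Fredholm of index zero on H\"older spaces of rotationally invariant functions
on $\Ss^n$. It is injective by Lemma~\ref{lem:linear}, hence invertible. We solve
\eqref{eq:fixed} by iteration, starting from $\phi=0$. By Lemma~\ref{lem:linear}
and \eqref{eq:S}, the iteration preserves the ball $\|\phi\|_*\leqslant\delta$ and
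has Lipschitz constant at most $C(a^{-1/20}+\delta)<\frac12$ on it. This proves
existence and uniqueness. Continuity follows from uniqueness and elliptic
estimates.
\end{proof}

\subsection{Forces}
Different bumps will feel forces of exponentially different sizes, so each force
must be computed with a small \emph{relative} error. We achieve this by integrating
the stress tensor over the boundary of the Voronoi cell
$\Omega_i=\{w_i\leqslant w_j\text{ for all }j\}$. For $u$ adapted to $X$, let
\[
T=du\otimes du-\tfrac12\big(|\nabla u|^2+a(a-2)u^2-a^2u^{p+1}\big)g_{\Hh^3}.
\]
If $\xi$ is a Killing field and $\mathbf n$ is the outer normal of $\Omega_i$, set
\[
\cF_{ij}(\xi)=-\int_{\Omega_i\cap\Omega_j}T(\xi,\mathbf n)=-\cF_{ji}(\xi)
\quad{\rm and}\quad\cF_i(\xi)=\sum_{j\ne i}\cF_{ij}(\xi).
\]
The \emph{force} $\mathbf F_i\in T_{x_i}\Hh^3$ is defined by
$\langle\mathbf F_i,\xi(x_i)\rangle=\cF_i(\xi)$ for all $\xi$ with
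$\nabla\xi(x_i)=0$. Let $e_{ij}$ be the unit vector at $x_i$ that points to $x_j$,
and put
\[
\ell_i=\min_{j\neq i}d_{ij}\quad{\rm and}\quad
\omega(d)=2\pi a\tanh^2(d/2)\,\sech^{2a}(d/2).
\]

\begin{lemma}\label{lem:forces}
Let $u$ be adapted to the $K$-regular set $X$, let $\mu\in(0,1)$ be fixed, and let
$\xi$ be a Killing field with $|\xi|+|\nabla\xi|\leqslant K$ at $x_i$.
\begin{itemize}
\item[{\rm(i)}] If $c_i=0$, then $\cF_i(\xi)=0$. If $c_i\neq0$ and
$\xi(x_i)=c_i/|c_i|$, then $\cF_i(\xi)\ne0$.
\item[{\rm(ii)}] For $0<D\leqslant2K$, one has
$\sum_{d_{ij}\geqslant D}|\cF_{ij}(\xi)|\leqslant Ca^2\sech^{2a}(D/2)$.
\item[{\rm(iii)}] Suppose that $d_{ij}\leqslant2K$ and that all other points of $X$
have distance at least $\frac12d_{ij}+\mu$ from the midpoint of $x_i$ and $x_j$.
Then
\[
\cF_{ij}(\xi)=\omega(d_{ij})\big(\langle\xi(x_i),e_{ij}\rangle+o(1)\big).
\]
\item[{\rm(iv)}] If $\ell_i\leqslant K$ and $\mu$ is small in terms of $K$, then
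\begin{equation}\label{eq:force}
\mathbf F_i=\sum_{j\neq i,\ d_{ij}\leqslant\ell_i+\mu}\omega(d_{ij})\,e_{ij}
+o\big(\omega(\ell_i)\big).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Proposition~\ref{prop:adapted}(i) gives
\begin{equation}\label{eq:T}
-T=a^2W^2\Big(\tfrac12\big(|\bb|^2+1-q\big)g_{\Hh^3}-\bb\otimes\bb+o(1)\Big).
\end{equation}
On $\Omega_i$ we have $W\leqslant KW_i$ and $|\xi|\leqslant Cw_i$. Since $\Omega_i$
is convex, the part of its boundary within distance $\rho$ of $x_i$ has area at
most $Ce^{2\rho}$. The faces in (ii) lie at distance at least $D/2$ from $x_i$, so
(ii) follows by summing over shells of unit width.

The same bounds justify the divergence theorem on $\Omega_i$. As
$\operatorname{div}T=-\mathcal E(u)\,du$, it yields
\begin{equation}\label{eq:poh}
\cF_i(\xi)=2a\int_{\Omega_i}W\zeta(y_i)\langle c_i,y_i\rangle\,du(\xi).
\end{equation}
On the support of the integrand,
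$du(\xi)=-\sqrt a\,\big(\langle\xi(x_i),y_i\rangle e^{-|y_i|^2/2}+o(1)\big)$. This
proves (i).

For (iii), let $\sigma$ be the distance to the midpoint. On the plane bisecting
$x_i$ and $x_j$ we have $w_i=\cosh(d_{ij}/2)\cosh\sigma$. The integral of $W_i^2$
over this plane is therefore $\frac{2\pi}{2a-1}\sech^{2a}(d_{ij}/2)$. The region
$\sigma>a^{-1/4}$ contributes a fraction $o(1)$ of it, even with the extra weight
$w_i$. The disc $\sigma\leqslant a^{-1/4}$ belongs to the face
$\Omega_i\cap\Omega_j$, and on it
\[
W=(2+o(1))W_i,\qquad\bb=o(1),\qquad1-q=\tanh^2(d_{ij}/2)+o(1).
\]
We insert this in \eqref{eq:T}. The claim follows because the tangential component
of a Killing field is constant along a geodesic.

For (iv), we check that (iii) applies whenever $d_{ij}\leqslant\ell_i+\mu$ and
$\mu$ is small. Otherwise, letting $\mu\to0$, we would find a limit configuration
with a point $x\ne x_j$ such that $d(x,x_i)\geqslant d_{ij}$ and $x$ lies within
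$d_{ij}/2$ of the midpoint. The equality case of the triangle inequality rules
this out. The sum in \eqref{eq:force} has a bounded number of terms, and the
remaining faces are controlled by (ii).
\end{proof}

Formula \eqref{eq:force} leaves us with a problem about points in hyperbolic space.

%====================================================
\section{Balanced configurations}\label{sec:traps}
%====================================================
No differential equation appears in this section. We first describe the
configurations that we need, and then construct them.

\subsection{Models and traps}
A point $x_i\in X$ is \emph{balanced} if $0$ lies in the convex hull of the
directions $e_{ij}$ to its nearest neighbors. This property passes to limits of
separated configurations.

From now on the $k=2l$ punctures are labeled and grouped in pairs. The pairs span
oriented geodesics $\gamma_0,\dots,\gamma_{l-1}$, which we parametrize by
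arclength, continuously in $\Lambda$. A \emph{configuration} consists of $l$
\emph{chains} $(x_{\alpha,j})_{j\in\Z}$ and finitely many \emph{free points} $R_m$.
We write $(t_{\alpha,j},z_{\alpha,j})$ for the Fermi coordinates of $x_{\alpha,j}$
around $\gamma_\alpha$.

\begin{definition}
A \emph{model} for $\Lambda$ is a configuration of distinct points with
$x_{\alpha,j}=\gamma_\alpha(\tau_\alpha+jd_\alpha)$, $d_\alpha>0$, in which the
nearest neighbors of $x_{\alpha,j}$ are exactly $x_{\alpha,j\pm1}$. It is
\emph{balanced} if its free points are balanced. It is \emph{simple} if each free
point has exactly two nearest neighbors, both on chains, and is their midpoint.
\end{definition}

Fix a model $X^*$ for $\Lambda^*$. A configuration is \emph{$\eta$-admissible} for
a nearby $\Lambda$ if, for all $\alpha,j,m$,
\begin{equation}\label{eq:adm}
|z_{\alpha,j}|\leqslant\eta,\quad
|t_{\alpha,j+1}-t_{\alpha,j}-d^*_\alpha|\leqslant\eta,\quad
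d(x_{\alpha,0},x^*_{\alpha,0})\leqslant\eta,\quad d(R_m,R_m^*)\leqslant\eta .
\end{equation}

\begin{definition}
A balanced model $X^*$ for $\Lambda^*$ is a \emph{trap} if the following hold for
every small $\eta>0$.
\begin{itemize}
\item[(T1)] $X^*$ is the only $\eta$-admissible balanced model for $\Lambda^*$.
\item[(T2)] There are $\Lambda^-$ arbitrarily close to $\Lambda^*$ with no
$\eta$-admissible balanced model.
\item[(T3)] There are $\Lambda^+$ arbitrarily close to $\Lambda^*$ with an
$\eta$-admissible simple model.
\end{itemize}
\end{definition}

\subsection{Construction of traps}
Fix a plane in $\Hh^3$ and a geodesic $\gamma_0$ in it. Let $\gamma_1$ be the
geodesic in this plane at distance $h>0$ from $\gamma_0$, on a fixed side, whose
common perpendicular with $\gamma_0$ joins $\gamma_0(0)$ to $\gamma_1(0)$. With
matching orientations,
\[
\cosh d\big(\gamma_0(t),\gamma_1(s)\big)=\cosh h\cosh t\cosh s-\sinh t\sinh s
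=A\cosh(s-f),
\]
where the functions $A(t,h)>0$ and $f(t,h)$ are given by
\[
A^2=1+\sinh^2h\cosh^2t\quad{\rm and}\quad\tanh f=\frac{\tanh t}{\cosh h}.
\]
Thus $\gamma_1(f)$ is the foot of the perpendicular from $\gamma_0(t)$.

Each free point will be governed by the following lemma.

\begin{lemma}\label{lem:fold}
Let $d>0$ and $\epsilon=\pm1$. Put $Q=\gamma_0(t)$, $P=\gamma_1(s)$,
$P'=\gamma_1(s+\epsilon d)$ and
\begin{equation}\label{eq:G}
G=\epsilon(f-s)-\frac d2+\arsinh\Big(\frac{\sinh(d/2)}{A}\Big).
\end{equation}
Let $\bar R$ be the midpoint of $P'$ and $Q$.
\begin{itemize}
\item[{\rm(i)}] The point $P$ lies outside, on or inside the sphere with diameter
$P'Q$ according as $G>0$, $G=0$ or $G<0$.
\item[{\rm(ii)}] Let $R\in\Hh^3$ be a balanced point whose set of nearest neighbors
is $\{P',Q\}$ or $\{P,P',Q\}$. Then $G\geqslant0$, and $G=0$ implies $R=\bar R$.
\end{itemize}
\end{lemma}

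\begin{proof}
Let $\rho=\frac12d(P',Q)$. The median formula gives
\begin{align*}
2\cosh\rho\,\big(\cosh d(P,\bar R)-\cosh\rho\big)
&=\cosh d(P,P')+\cosh d(P,Q)-\cosh d(P',Q)-1\\
&=2\sinh\tfrac d2\,\Big(\sinh\tfrac d2-A\sinh\big(\epsilon(s-f)+\tfrac d2\big)\Big),
\end{align*}
which proves (i). It also proves (ii) when $R=\bar R$. If $R\ne\bar R$, then by
balancing some nearest neighbor $x$ makes an angle of at least $\pi/2$ with
$\bar R$ at $R$. Then $d(\bar R,x)>d(R,x)\geqslant\rho$. Hence $x=P$ and $G>0$.
\end{proof}

For parameters $\pp=(\tau_0,d_0,h)$ and $m=1,\dots,5$, let $t_m=\tau_0+4md_0$ and
$Q_m=\gamma_0(t_m)$. Let $\mathsf B_m$ be the closed ball whose diameter is the
perpendicular from $Q_m$ to $\gamma_1$. Take $\pp=(0,h/4,h)$, rescale by $1/h$ and
let $h\to0$. The limit consists of two parallel Euclidean lines at distance one
and five balls tangent to both, with centers at mutual distance at least one.
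Hence there is a small open ball $\cP$ of parameters on which
\begin{equation}\label{eq:P}
\begin{gathered}
d_0<h/2,\quad\text{and $\mathsf B_m$ contains neither the center of another
$\mathsf B_{m'}$}\\
\text{nor a point $\gamma_0(\tau_0+jd_0)$ other than $Q_m$.}
\end{gathered}
\end{equation}

If $k>4$, let $\gamma_\alpha$ for $2\leqslant\alpha<l$ be the translate of
$\gamma_1$ along $\gamma_0$ by the distance $(\alpha-1)Jd_0$. Here $J$ is a fixed
integer, so large that the translates of $\gamma_1\cup\bigcup_m\mathsf B_m$ are
far apart for all $\pp\in\cP$. Let $\Lambda(\pp)$ be the set of endpoints of
$\gamma_0,\dots,\gamma_{l-1}$. It lies on a round circle.

\begin{proposition}\label{prop:trap}
Every nonempty open set $\cP'\subset\cP$ contains a point $\pp^*$ such that
$\Lambda(\pp^*)$ has a trap. The least distance between points of the trap is
$d_1^*$, and it can be taken as small as we wish. The configurations in {\rm(T2)}
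and {\rm(T3)} can be taken of the form $\Lambda(\pp)$ with $\pp$ arbitrarily close
to $\pp^*$.
\end{proposition}

\begin{proof}
We treat $k=4$ in three steps, and the general case in a fourth.

\noindent{\it Step 1: General position.}

\noindent For fixed $h$, consider the five analytic functions of $t$
\[
1,\qquad f,\qquad f_t=\frac{\cosh h}{A^2},\qquad tf_t,\qquad
f_h=-\frac{\sinh h\sinh t\cosh t}{A^2}.
\]
They are linearly independent. Indeed, $f_t$ has simple poles in the complex plane,
so $f$ is the only one without a meromorphic extension. After multiplication by
$A^2$, the other four are multiples of $A^2$, $1$, $t$ and $\sinh2t$.

Form the $5\times5$ matrix of their values at $t_1,\dots,t_5$. Its determinant,
and the five $4\times4$ minors formed from the first four functions, are analytic
in $(\tau_0,d_0)\in\R^2$. None vanishes identically, since a Taylor coefficient at
$d_0=0$ is a nonzero multiple of the corresponding Wronskian. We choose
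$\pp^0\in\cP'$ at which all six numbers are nonzero, and denote by $s_m$ the value
of $f(t_m,h)$ at $\pp^0$.

\noindent{\it Step 2: Five simultaneous coincidences.}

\noindent For signs $\epsilon_m$, define functions of the five variables
$(\tau_1,\lambda,\tau_0,d_0,h)$ by
\[
G^\infty_m=\epsilon_m\big(f(t_m,h)-\tau_1-\lambda s_m\big).
\]
They vanish at $(0,1,\pp^0)$. By Step 1 their differentials there form a basis, and
by Cramer's rule $dh=\sum\beta_m\,dG_m^\infty$ with every $\beta_m\neq0$. We choose
the signs so that every $\beta_m>0$.

Let $I$ be a large integer, and set
\[
d_1=\lambda/I,\qquad j_m=\lfloor Is_m\rfloor,\qquad
P_m=\gamma_1(\tau_1+j_md_1),\qquad P_m'=\gamma_1\big(\tau_1+(j_m+\epsilon_m)d_1\big).
\]
Let $G_m$ be the function \eqref{eq:G} for $P_m,P_m',Q_m$. As $I\to\infty$, the map
$G=(G_1,\dots,G_5)$ converges to $G^\infty$ in $\mathcal C^1_{\rm loc}$. For large
$I$ it therefore has a zero $(\tau_1^*,\lambda^*,\pp^*)$, which tends to
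$(0,1,\pp^0)$. At this zero $dG$ is invertible, and $dh$ is still a combination of
the $dG_m$ with positive coefficients. We fix a large $I$. Near the zero the $G_m$
are coordinates, and Taylor's theorem gives
\begin{equation}\label{eq:simplex}
G_1,\dots,G_5\geqslant0\quad\Longrightarrow\quad h-h^*\geqslant c\,|G| .
\end{equation}

\noindent{\it Step 3: The trap.}

\noindent Let $X^*$ consist of the two chains with these parameters and the
midpoints $R_m^*$ of $P_m'$ and $Q_m$. As $I\to\infty$, the ball with diameter
$P_m'Q_m$ converges to $\mathsf B_m$. Its boundary passes through the consecutive
points $P_m$ and $P'_m$, so by strict convexity it contains no other point of that
chain. By \eqref{eq:P}, for large $I$ the configuration $X^*$ is a balanced model,
and the nearest neighbors of $R_m^*$ are exactly $P_m,P_m',Q_m$.

Consider a balanced model close to $X^*$, with $h$ close to $h^*$. The nearest
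neighbors of $R_m$ are among $P_m,P_m',Q_m$. They include $P_m'$ and $Q_m$, since
these are the only two whose directions are nearly opposite.
Lemma~\ref{lem:fold}(ii) gives $G_m\geqslant0$ for all $m$. By \eqref{eq:simplex},
this is impossible if $h<h^*$, which proves (T2). If $h=h^*$, then $G=0$, and the
model is $X^*$ by Lemma~\ref{lem:fold}(ii). This proves (T1). For (T3), take the
parameters at which $G=(\sigma,\dots,\sigma)$ with $\sigma>0$ small, and put $R_m$
at the midpoint of $P_m'$ and $Q_m$. This model is simple by
Lemma~\ref{lem:fold}(i).

\noindent{\it Step 4: More punctures.}

\noindent If $k>4$, we add to $X^*$, and to the simple models of Step 3, the
translates by $(\alpha-1)Jd_0$ of the chain on $\gamma_1$ and of the five free
points. These translations preserve the chain on $\gamma_0$, so (T3) still holds.
Properties (T1) and (T2) follow by applying Step 3 to each pair
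$\gamma_0,\gamma_\alpha$.
\end{proof}

%====================================================
\section{The proof of disconnectedness}\label{sec:components}
%====================================================
We fix a trap $X^*$ for $\Lambda^*$ and attach to it a set of solutions. We show
that this set is compact and open, and then that it is nonempty for suitable
punctures.

\subsection{Preliminaries}
Take $\eta>0$ small and let $\cO$ be a small compact neighborhood of $\Lambda^*$ in
the space of configurations in $\Ss^2$. Since balancing passes to limits, (T1)
allows us to arrange that
\begin{equation}\label{eq:interior}
\text{for $\Lambda\in\cO$, every $\eta$-admissible balanced model is
$\tfrac\eta4$-admissible.}
\end{equation}

Let $X$ be $\eta$-admissible for some $\Lambda\in\cO$. We also allow a
\emph{truncation} of such a configuration, in which only the chain points with
$|j|\leqslant M$ are kept, with $M$ large. Put
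$\ell_{\alpha,j}=d(x_{\alpha,j},x_{\alpha,j+1})$, so that
$|\ell_{\alpha,j}-d_\alpha^*|\leqslant3\eta$. On a fixed compact set $X$ is close
to $X^*$, and outside a large compact set the geodesics are far apart. Hence there
are $K$ and $\mu_0>0$, depending only on the trap, such that $X$ is $K$-regular,
$\ell_i\leqslant K$ for all $i$, and
\begin{equation}\label{eq:margin}
d(x_{\alpha,j},x)\geqslant d_\alpha^*+\mu_0\quad{\rm for}\quad
x\in X\setminus\{x_{\alpha,j-1},x_{\alpha,j},x_{\alpha,j+1}\}.
\end{equation}
We assume that $10\eta$ is less than $\mu_0$ and less than each $d_\alpha^*$. For
small $\mu$, the sum in \eqref{eq:force} at a chain point then involves only its
two neighbors on the chain.

The errors in \eqref{eq:force} could accumulate along an infinite chain. The next
lemma prevents this. Let $\xi_\alpha=\partial_t$ be the Killing field that
translates along $\gamma_\alpha$. For $u$ adapted to $X$, put
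\[
\Phi_{\alpha,j}=\sum_{i=1}^{j}\cF_{(\alpha,i)}(\xi_\alpha)\quad(j>0),\qquad
\Phi_{\alpha,j}=-\sum_{i=j+1}^{0}\cF_{(\alpha,i)}(\xi_\alpha)\quad(j<0).
\]
For a truncation we take $-M\leqslant j<M$.

\begin{lemma}\label{lem:flux}
If $\eta$ is small and $a$ is large, independently of $j$ and $M$, then
\[
\Phi_{\alpha,j}=B\,\omega(\ell_{\alpha,j})-B'\omega(\ell_{\alpha,0})
\quad{\rm for\ some}\quad B,B'\in[\tfrac12,2].
\]
\end{lemma}

\begin{proof}
We claim that there is $j_0$ such that, for $j_0<|j|<M$, the cell of
$x_{\alpha,j}$ meets only the cells of $x_{\alpha,j\pm1}$. Here $M=\infty$ if $X$
is not truncated. By \eqref{eq:fermi}, the function $w_{\alpha,j}$ equals
$\cosh|z|\cosh(t-t_{\alpha,j})$ up to a factor between $e^{-\eta}$ and $e^\eta$.
For small $\eta$, the inequalities $w_{\alpha,j}\leqslant w_{\alpha,j\pm1}$ thus
force $|t-t_{\alpha,j}|\leqslant\frac23d_\alpha^*$. In this slab
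$w_{\alpha,i}>w_{\alpha,j}$ for $|i-j|\geqslant2$. The other chains and the free
points project to a bounded part of $\gamma_\alpha$. By the second line of
\eqref{eq:fermi}, they too are farther than $x_{\alpha,j}$ from every point of the
slab when $|j|$ is large. This proves the claim.

In the sum $\Phi_{\alpha,j}$ the faces between consecutive chain points cancel,
except for the first and the last. By \eqref{eq:margin},
Lemma~\ref{lem:forces}(iii) applies to these two faces, and the inner products in
it are close to $1$ for small $\eta$. All other faces belong to at most $2j_0+1$
cells. By \eqref{eq:margin} and Lemma~\ref{lem:forces}(ii), they contribute
$o(\omega(\ell_{\alpha,0}))$.
\end{proof}

Suppose that $u$ solves \eqref{eq:hyp} and is adapted to an $\eta$-admissible
configuration for $\Lambda$. Then $u$ is comparable to
$\sum_\alpha\sech^a\dist(\cdot,\gamma_\alpha)$, with constants depending on $a$.
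So $U=|x''|^{-a}u$ is locally bounded above and below on $\Ss^n\setminus\Lambda$,
and it extends smoothly across $\Ss^2\setminus\Lambda$, which has codimension at
least two. Near each puncture the metric is comparable to a cylindrical one, and
so it belongs to $\cM^n_\Lambda$. For $\Lambda\in\cO$, we denote the set of
metrics that arise in this way by $\cU_\Lambda\subset\cM^n_\Lambda$.

\subsection{Confinement}
We first show that solutions cannot reach the boundary of the admissible region.

\begin{lemma}\label{lem:confine}
For large $a$ and all $\Lambda\in\cO$, the configuration of each element of
$\cU_\Lambda$ is $\frac\eta2$-admissible. If $\Lambda^-\in\cO$ is as in {\rm(T2)},
then $\cU_{\Lambda^-}$ is empty for large $a$.
\end{lemma}

\begin{proof}
Take any sequence of such solutions with $a\to\infty$. After passing to a
subsequence, the punctures and each point of the configuration converge. All
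multipliers vanish, so all forces and all $\Phi_{\alpha,j}$ vanish.
Lemma~\ref{lem:flux} gives
\[
\sup_j|\ell_{\alpha,j}-\ell_{\alpha,0}|\to0 .
\]
By \eqref{eq:force}, the angle of the chain at $x_{\alpha,j}$ tends to $\pi$,
uniformly in $j$. Now translate the chains along their axes by arbitrary amounts.
Every limit lies on a complete geodesic within distance $\eta$ of the axis, hence
on the axis. This shows that $\sup_j|z_{\alpha,j}|\to0$.

Dividing \eqref{eq:force} by $\omega(\ell_i)$ at a free point and passing to the
limit, we see that the limit point is balanced. The limit configuration is
therefore an $\eta$-admissible balanced model, and the quantities in
\eqref{eq:adm} converge uniformly in $j$. Both assertions now follow, the first
from \eqref{eq:interior} and the second from (T2).
\end{proof}

\begin{proposition}\label{prop:clopen}
Let $a$ be large and fixed, and let $\Lambda_\nu\to\Lambda$ in $\cO$.
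\begin{itemize}
\item[{\rm(i)}] Every sequence $g_\nu\in\cU_{\Lambda_\nu}$ has a subsequence that
converges to an element of $\cU_\Lambda$.
\item[{\rm(ii)}] If $g_\nu\in\cM^n_{\Lambda_\nu}$ converges to $g\in\cU_\Lambda$,
then $g_\nu\in\cU_{\Lambda_\nu}$ for large $\nu$.
\end{itemize}
In particular, $\cU_\Lambda$ is a union of compact connected components of
$\cM^n_\Lambda$. The Delaunay asymptotes of its elements are nonconstant.
\end{proposition}

\begin{proof}
For (i), we extract a subsequence along which each point of the configuration
converges. The sums $W$ then converge locally uniformly on $\Ss^n\setminus\Lambda$
in the spherical gauge. Elliptic estimates give a limit of the solutions, and all
the defining conditions are closed.

For (ii), Lemma~\ref{lem:symmetry} allows us to write $g_\nu$ and $g$ in the
hyperbolic gauge, as $u_\nu$ and $u$. By Lemma~\ref{lem:confine} and
Proposition~\ref{prop:adapted}, the set $X(u)$ is $\frac\eta2$-admissible and
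$\|u/W-1\|_*\leqslant\delta/2$. Consider one end, say $t\to\infty$ along
$\gamma_\alpha$, and let $D=v_\infty(t)\sech^a|z|$ be its asymptote. This function
is a limit of translates of $u$. It is therefore adapted to a single chain, with
the bound $\delta/2$, and this chain satisfies the first two conditions in
\eqref{eq:adm} with $\eta/2$. By Proposition~\ref{prop:adapted}(ii) the chain is
$X(D)$. In particular, $v_\infty$ is not constant.

Let $L$ be large and $\varepsilon$ small. By Lemma~\ref{lem:ends} there is $t_*$
with the following property. For large $\nu$ and every $t'\geqslant t_*$, the
function $v_\nu$ is $\varepsilon$-close in $\mathcal C^2$ to a translate of
$v_\infty$ on the slab $|t-t'|\leqslant L$. We choose one $t_*$ for all the ends.
Outside the $k$ caps $\{t>t_*+L\}$, the metrics $g_\nu$ converge to $g$.

The points of $X(u)$ and $X(D)$ are nondegenerate critical points with value
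greater than $\frac34$. Hence, in each of the regions above, $X(u_\nu)$ is a small
perturbation of $X(u)$ or of a translate of $X(D)$. For small $\varepsilon$ it
follows that $X(u_\nu)$ is an $\eta$-admissible configuration for $\Lambda_\nu$.
Let $W_\nu$ be the corresponding sum. By \eqref{eq:fermi}, the points outside a
slab contribute at most a fraction $Ce^{-L}$ of $W_\nu$ at the middle of the slab.
Likewise, the points in a cap $\{t>t_*+L\}$ contribute at most this fraction where
$t\leqslant t_*$. The same is true for the sums attached to $u$ and $D$. Therefore
\[
|u_\nu/W_\nu-1|\leqslant\tfrac\delta2\varrho_\nu+\varepsilon'\quad{\rm on}\quad\Hh^3,
\]
where $\varepsilon'$ can be made arbitrarily small by the choice of $L$ and
$\varepsilon$. Since $\varrho_\nu\geqslant a^{-2}$ and $a$ is fixed, $u_\nu$ is
adapted to $X(u_\nu)$ for large $\nu$.
\end{proof}

\subsection{Existence}
It remains to produce one solution in the confined set.

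\begin{proposition}\label{prop:exist}
Let $\Lambda^+$ be an interior point of $\cO$ that has an $\frac\eta2$-admissible
simple model. There is a neighborhood $\cO^+$ of $\Lambda^+$ such that, for all
large $a$, the set $\cU_\Lambda$ is nonempty for every $\Lambda\in\cO^+$.
\end{proposition}

\begin{proof}
Let $\tau_\alpha,d_\alpha$ be the parameters of the simple model, and let
$\varepsilon>0$ be small. We solve a truncated problem by a degree argument, and
then let $M\to\infty$.

\noindent{\it Step 1: The unknowns.}

\noindent On each chain we fix $t_{\alpha,0}=\tau_\alpha$,
$t_{\alpha,1}=\tau_\alpha+d_\alpha$ and $z_{\alpha,\pm M}=0$. The unknowns are
\[
|z_{\alpha,j}|\leqslant\varepsilon\quad(|j|<M),\qquad
\sigma_{\alpha,j}=t_{\alpha,j+1}-t_{\alpha,j}-d_\alpha\in[-3\varepsilon,3\varepsilon]
\quad(-M\leqslant j<M,\ j\ne0).
\]
In the model, each free point is the midpoint of two chain points. We describe
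$R_m$ by Fermi coordinates $(\hat t_m,\hat z_m)$ around the geodesic through the
current positions of these two points, with origin at their midpoint, and require
$|\hat t_m|,|\hat z_m|\leqslant\varepsilon$.

The unknowns range over a product of balls. If $\varepsilon$ and $\cO^+$ are small,
each resulting configuration is a truncation of an $\eta$-admissible one.
Moreover, for small $\mu$ only the two designated chain points can occur in
\eqref{eq:force} at $R_m$. Let $u$ be the adapted function given by
Proposition~\ref{prop:adapted}(iii). By \eqref{eq:poh}, the forces and the
$\Phi_{\alpha,j}$ are continuous in the unknowns.

\noindent{\it Step 2: Signs on the boundary.}

\noindent The following statements hold for large $a$, uniformly in $M$ and in
$\Lambda\in\cO^+$.

If $\sigma_{\alpha,j}=\pm3\varepsilon$, then
$\pm(\ell_{\alpha,j}-\ell_{\alpha,0})\geqslant\varepsilon$. By
Lemma~\ref{lem:flux}, $\pm\Phi_{\alpha,j}<0$.

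If $|z_{\alpha,j}|=\varepsilon$, then both neighbors of $x_{\alpha,j}$ lie in the
strictly convex tube $\{|z|\leqslant\varepsilon\}$. The directions to them have
radial component at most $-c(\varepsilon)<0$. By \eqref{eq:force}, the force has
negative radial component. The same argument applies at $R_m$ when
$|\hat z_m|=\varepsilon$.

If $\hat t_m=\pm\varepsilon$, then the nearer of the two chain points dominates in
\eqref{eq:force}. The axial component of the force at $R_m$ then has the sign of
$\hat t_m$.

We pair $\sigma_{\alpha,j}$ with $\Phi_{\alpha,j}$, and $\hat t_m$ with the axial
component of the force. We pair $z_{\alpha,j}$ and $\hat z_m$ with the part of the
force orthogonal to $\partial_t$, carried to the axis by parallel transport. The
resulting map has degree $\pm1$ on the product of balls, so it has a zero.

\noindent{\it Step 3: The multipliers vanish.}

\noindent At this zero the force vanishes at each free point. At a chain point
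$i=(\alpha,j)$ with $|j|<M$, differences of the $\Phi_{\alpha,j}$ give
$\cF_i(\xi_\alpha)=0$. We also have $\cF_i(\xi)=0$ when $\xi(x_i)\perp\partial_t$
and $\nabla\xi(x_i)=0$. Every unit vector at $x_i$ is the value of a combination
of these fields with bounded coefficients. By Lemma~\ref{lem:forces}(i), all
multipliers vanish except possibly those at $x_{\alpha,\pm M}$.

Now fix $a$ and let $M\to\infty$. A subsequence converges to a solution of
\eqref{eq:hyp} that is adapted to an $\eta$-admissible configuration.
\end{proof}

We can now combine several traps.

\begin{proof}[Proof of Theorem~\ref{thm:components}]
Take a trap from Proposition~\ref{prop:trap}. By (T3) and
Proposition~\ref{prop:exist}, there are $\pp_1^+\in\cP$ and a compact neighborhood
$\cO_1^+$ of $\Lambda(\pp_1^+)$ on which the associated sets $\cU^1_\Lambda$ are
nonempty for large $n$. We apply Proposition~\ref{prop:trap} again, to the open set
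of those $\pp\in\cP$ for which $\Lambda(\pp)$ is interior to $\cO_1^+$, and choose
the new $d_1^*$ at least four times smaller. Continuing in this way, we obtain
compact sets $\cO_1^+\supset\cO_2^+\supset\cdots$ with nonempty interior. For
$\Lambda\in\cO^+_N$ and $n\geqslant n_0(N)$, each of
$\cU^1_\Lambda,\dots,\cU^N_\Lambda$ is nonempty. By Proposition~\ref{prop:clopen},
each is a union of compact components.

These sets are disjoint. Indeed, a solution determines its configuration $X(u)$,
and the infimum of the distances between points of $X(u)$ is within
$3\eta\leqslant\frac3{10}d_1^*$ of the corresponding $d_1^*$. This proves the first
assertion. For the second, take $\Lambda\in\bigcap_N\cO_N^+$.
\end{proof}

%====================================================
\section{The proof of degeneracy}\label{sec:degenerate}
%====================================================
We obtain the degenerate metrics by following a confined set until it disappears.

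\begin{proof}[Proof of Theorem~\ref{thm:degenerate}]
Fix a trap from Proposition~\ref{prop:trap}, with $\eta$ and $\cO$ as in
\S~\ref{sec:components}. Choose $\pp^+$ and $\pp^-$ so close to $\pp^*$ that
\[
\Lambda_\sigma=\Lambda\big((1-\sigma)\pp^++\sigma\pp^-\big),\qquad0\leqslant\sigma\leqslant1,
\]
stays in the interior of $\cO$. We can arrange that $\Lambda_0$ has an
$\frac\eta2$-admissible simple model and that $\Lambda_1$ is as in (T2). For large
$n$, Proposition~\ref{prop:exist} gives $\cU_{\Lambda_0}\neq\emptyset$, and
Lemma~\ref{lem:confine} gives $\cU_{\Lambda_1}=\emptyset$. Let
\[
\bar\sigma=\sup\{\sigma:\cU_{\Lambda_\sigma}\ne\emptyset\}\quad{\rm and}\quad
\Lambda=\Lambda_{\bar\sigma}.
\]
By Proposition~\ref{prop:clopen}, the set $\cU_\Lambda$ is a nonempty union of
compact components. In particular, $\bar\sigma<1$.

Let $g\in\cU_\Lambda$ and let $\sigma_\nu>\bar\sigma$ tend to $\bar\sigma$. If $g$
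were a limit of metrics $g_\nu\in\cM^n_{\Lambda_{\sigma_\nu}}$, then
Proposition~\ref{prop:clopen}(ii) would place $g_\nu$ in the empty set
$\cU_{\Lambda_{\sigma_\nu}}$ for large $\nu$. So $g$ is not such a limit. By
Lemma~\ref{lem:deform}, it is degenerate.
\end{proof}

\begin{remark}
The proof applies to every continuous path in $\cO$ from $\Lambda_0$ to
$\Lambda_1$. The configurations that carry degenerate metrics therefore separate
these two points in $\cO$. They cannot be avoided by moving the punctures off the
circle within $\Ss^2$.
\end{remark}

%====================================================
\section{Extensions and open problems}\label{sec:outlook}
%====================================================
We end with some questions that the argument leaves open.

\subsection{The shape of the components}
For $k=4$ and $h>h^*$, each free point has two balanced positions when $G_m>0$: the
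midpoint of $P_m'Q_m$ and the circumcenter of $P_mP'_mQ_m$. The two merge when
$G_m=0$. The balanced models thus form $32$ copies of a four-simplex, glued into a
four-sphere. We expect the confined set of solutions to be a four-sphere that
shrinks to an isolated point of the moduli space. We have not proved this, since
it would require derivatives of the error in \eqref{eq:force}.

\subsection{Other dimensions, punctures and orders}
Our results say nothing about low dimensions or about an odd number of punctures.
The most interesting remaining case is the thrice-punctured sphere, where the
moduli space might still be a ball of nondegenerate metrics. The traps of
\S~\ref{sec:traps} do not depend on the order of the equation. We therefore expect
both theorems to hold for the fractional moduli spaces introduced in \cite{ADORW}.
A proof would need nonlocal versions of Lemma~\ref{lem:deform} and of the uniform
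estimates in \S~\ref{sec:estimates}.

\begin{thebibliography}{99}

\bibitem{ADORW} J.~H. Andrade, A.~DelaTorre, J.~M. do \'O, J.~Ratzkin and J.~Wei,
\emph{Classification of fractional, singular Yamabe metrics on a twice-punctured
sphere I}, arXiv preprint (2025).

\bibitem{ADKRWY} J.~H. Andrade, A.~DelaTorre, T.~K\"onig, J.~Ratzkin, J.~Wei and
H.~Yang, \emph{Classification of Delaunay-type singular solutions to higher-order
fractional Yamabe equations}, arXiv:2612.27151.

\bibitem{AMPW} W.~Ao, M.~Musso, F.~Pacard and J.~Wei, \emph{Solutions without any
symmetry for semilinear elliptic problems}, J. Funct. Anal. \textbf{270} (2016),
884--956.

\bibitem{Brendle} S.~Brendle, \emph{Blow-up phenomena for the Yamabe equation},
J. Amer. Math. Soc. \textbf{21} (2008), 951--979.

\bibitem{CGS} L.~Caffarelli, B.~Gidas and J.~Spruck, \emph{Asymptotic symmetry and
local behavior of semilinear elliptic equations with critical Sobolev growth},
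Comm. Pure Appl. Math. \textbf{42} (1989), 271--297.

\bibitem{ChenMa} H.~Chen and L.~Ma, \emph{Complete conformal metrics of constant
positive scalar curvature with prescribed isolated singularities},
arXiv:2610.31058.

\bibitem{DMS} P.~d'Avenia, E.~Montefusco and M.~Squassina, \emph{On the logarithmic
Schr\"odinger equation}, Commun. Contemp. Math. \textbf{16} (2014), 1350032.

\bibitem{GKKRS} K.~Gro{\ss}e-Brauckmann, N.~Korevaar, R.~Kusner, J.~Ratzkin and
J.~Sullivan, \emph{Coplanar $k$-unduloids are nondegenerate}, Int. Math. Res. Not.
(2009), 3391--3416.

\bibitem{GKS} K.~Gro{\ss}e-Brauckmann, R.~Kusner and J.~Sullivan, \emph{Coplanar
constant mean curvature surfaces}, Comm. Anal. Geom. \textbf{15} (2007), 985--1023.

\bibitem{GrossiPistoia} M.~Grossi and A.~Pistoia, \emph{On the effect of critical
points of distance function in superlinear elliptic problems}, Adv. Differential
Equations \textbf{5} (2000), 1397--1420.

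\bibitem{GuiWei} C.~Gui and J.~Wei, \emph{Multiple interior peak solutions for some
singularly perturbed Neumann problems}, J. Differential Equations \textbf{158}
(1999), 1--27.

\bibitem{HJWXZ} Z.-C. Han, Q.~Jiang, H.-Y. Wang, J.~Xiong and L.~Zhang,
\emph{Isolated singularities of solutions to the Yamabe equation in higher
dimensions I, II}, arXiv:2609.28323 and arXiv:2610.24703.

\bibitem{JLX} T.~Jin, Y.~Liao and J.~Xiong, \emph{Classification and asymptotics
for the fractional Yamabe equation with an isolated singularity}, preprint (2026).

\bibitem{Kapouleas} N.~Kapouleas, \emph{Complete constant mean curvature surfaces
in Euclidean three-space}, Ann. of Math. \textbf{131} (1990), 239--330.

\bibitem{Konig} T.~K\"onig, \emph{Classification and non-degeneracy of
Delaunay-type solutions to the polyharmonic Yamabe equation}, arXiv:2612.02331.

\bibitem{KMPS} N.~Korevaar, R.~Mazzeo, F.~Pacard and R.~Schoen, \emph{Refined
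asymptotics for constant scalar curvature metrics with isolated singularities},
Invent. Math. \textbf{135} (1999), 233--272.

\bibitem{LiZhang} W.~Li and H.~Zhang, \emph{Singular Yamabe metrics on complements
of closed sets}, arXiv:2610.21963.

\bibitem{Malchiodi} A.~Malchiodi, \emph{Some new entire solutions of semilinear
elliptic equations on $\R^n$}, Adv. Math. \textbf{221} (2009), 1843--1909.

\bibitem{MP} R.~Mazzeo and F.~Pacard, \emph{Constant scalar curvature metrics with
isolated singularities}, Duke Math. J. \textbf{99} (1999), 353--418.

\bibitem{MPU} R.~Mazzeo, D.~Pollack and K.~Uhlenbeck, \emph{Moduli spaces of
singular Yamabe metrics}, J. Amer. Math. Soc. \textbf{9} (1996), 303--344.

\bibitem{Pollack} D.~Pollack, \emph{Compactness results for complete metrics of
constant positive scalar curvature on subdomains of $S^n$}, Indiana Univ. Math. J.
\textbf{42} (1993), 1441--1456.

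\bibitem{Schoen88} R.~Schoen, \emph{The existence of weak solutions with prescribed
singular behavior for a conformally invariant scalar equation}, Comm. Pure Appl.
Math. \textbf{41} (1988), 317--392.

\bibitem{Schoen91} R.~Schoen, \emph{On the number of constant scalar curvature
metrics in a conformal class}, in: Differential geometry, Pitman Monogr. Surveys
Pure Appl. Math. \textbf{52}, Longman, 1991, 311--320.

\bibitem{WangZhang} Z.-Q. Wang and C.~Zhang, \emph{Convergence from power-law to
logarithm-law in nonlinear scalar field equations}, Arch. Ration. Mech. Anal.
\textbf{231} (2019), 45--61.

\end{thebibliography}

\end{document}
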